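\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\IE}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sa}{\mathsf a}
\newcommand{\sv}{\mathsf v}
\newcommand{\Pf}{\mathsf P_{\rm far}}
\newcommand{\PL}{\mathsf P_{L}}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bj}{\mathbf j}
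\newcommand{\Uin}{U^{\rm in}}
\newcommand{\Uap}{U^{\rm app}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Maxwell's equations in Kolmogorov turbulence]{The White-Noise Limit of Maxwell's Equations in Kolmogorov Turbulence and Its Range of Validity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the It\^o--Schr\"odinger model of beam propagation from the time-harmonic Maxwell equations in a Gaussian turbulent medium, with no absorption and no forward-scattering assumption. The approximation is pathwise, has a polynomial rate, and is uniform in the inner and outer scales, which may be zero and infinite. For the Kolmogorov spectrum with zero inner scale and fixed outer scale we find the exact order of the error. It becomes of order one when the Rytov variance reaches $(k_0L_z)^{5/12}$, where $k_0$ is the wavenumber and $L_z$ the path length. The proof rests on a non-trapping resolvent estimate, which holds with overwhelming probability although the permittivity is only H\"older continuous.
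\end{abstract}

\maketitle

\section{Introduction}

Turbulent mixing makes the refractive index of air fluctuate on all scales between an inner scale $\ell_0$ and an outer scale $L_0$. In this range the index looks like a H\"older continuous function of exponent $1/3$. The ratio $L_0/\ell_0$ diverges with the Reynolds number, and for millimeter waves $\ell_0$ is not even large compared with the wavelength.

The theory of beam wander, broadening and scintillation in such a medium rests on three simplifications of Maxwell's equations. One drops depolarization, then backscattering and wide-angle scattering, and finally the correlations of the medium along the path \cite{Ta}. The outcome is the It\^o--Schr\"odinger, or white-noise, model \cite{DP}, which is the starting point of rigorous work on scintillation and speckle \cite{GS16,BN}.

Fannjiang and S\o lna \cite{FS} justified the third step. They start from the parabolic wave equation, hold $\ell_0$ and $L_0$ fixed relative to the Fresnel length, and remove these cutoffs only afterwards, in the limiting model. In this paper we justify all three steps at once, in a medium that need not have either cutoff. We also determine how strong the turbulence can be before the approximation fails.

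\subsection{The rescaled Maxwell system}

Let $k_0$ be the wavenumber and $L_z$ the length of the path. We measure all lengths in units of the Fresnel length $L_f=\sqrt{L_z/k_0}$. Both the wavenumber and the path length then equal
\[
k=\sqrt{k_0L_z}\gg1 .
\]
The small parameter of \cite{FS} is $\varepsilon=k^{-1/2}$. Write $X=(x,Z)\in\R^2\times\R$ and $Z=kz$, so that the path is $0\le z\le1$. The fields solve
\begin{equation}\label{max}
\curl E=ikB,\qquad \curl B=-ik(1+q)E\qquad\text{in }\R^3,
\end{equation}
where
\begin{equation}\label{q}
q(X)=2\sigma k^{-3/2}\chi(X/k)V(X).
\end{equation}
Here $V$ is the normalized random field and $\sigma\ge1$ is the strength of the turbulence. The profile $\chi$ is a fixed real smooth function with compact support in $\{|X|<1,\ Z>0\}$. We assume that $\chi(x,z)=\chi_0(z)$ for small $|x|$ and that $\chi_0\not\equiv0$. The turbulent region thus has size comparable to $L_z$ in every direction.

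\subsection{Model spectra}

Let $\zeta=(p,\xi)$ be dual to $(x,Z)$ and let $\Phi=a^2$ be the spectral density of $V$. The main example is the modified von K\'arm\'an spectrum
\begin{equation}\label{vk}
\Phi(\zeta)=(\eta^2+|\zeta|^2)^{-H-3/2}e^{-|\zeta|^2/\rho^2},\qquad 0\le\eta\le1\le\rho\le\infty,
\end{equation}
where $\eta$ and $\rho$ are proportional to $L_f/L_0$ and $L_f/\ell_0$. Throughout,
\[
0<H<\tfrac12,\qquad \alpha=1+2H\in(1,2).
\]
Kolmogorov's value is $H=1/3$. In that case $\sigma^2$ is a constant multiple of the Rytov variance $C_n^2k_0^{7/6}L_z^{11/6}$.

More generally, we allow any $a\ge0$ which is even in $p$, even in $\xi$, twice continuously differentiable in $\xi$ for $p\neq0$, and satisfies
\begin{equation}\label{spec}
|\partial_\xi^ja(\zeta)|\le K(\eta+|\zeta|)^{-H-3/2-j},\qquad j=0,2,
\end{equation}
for some $\eta\in[0,1]$. The spectra \eqref{vk} do so with $K$ independent of $\eta$ and $\rho$.

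Let $\hat w$ be the Fourier transform of a real white noise on $\R^3$, normalized by $\IE|\hat w(d\zeta)|^2=d\zeta$. We set
\begin{equation}\label{V}
V(X)=\int\big(e^{i\zeta\cdot X}-\iota(\zeta)\big)a(\zeta)\,\hat w(d\zeta).
\end{equation}
If $\eta\ge1/k$ we take $\iota=0$, and $V$ is stationary. If $\eta<1/k$ we take $\iota=1_{\{|\zeta|\le1/k\}}$. This removes the constant that eddies larger than the path contribute to the mean index, a constant which diverges when $\eta=0$.

\subsection{White noise scaling}

Put
\begin{equation}\label{par}
\ell=\min(\eta^{-1},k),\qquad y=\sigma k^{-1/2}\ell^H,\qquad
\ff=\sigma k^{-\alpha/4},\qquad \fm=y\min(\ell,\sigma^{2/\alpha}).
\end{equation}
The number $\ell$ is the size of the largest relevant eddies, and $y$ is the typical size of $kq$. The width of the transmitted beam and its spread in $p$ are both of order $\sigma^{2/\alpha}$. Thus $\ff\ll1$ is the Fresnel condition $k_0L_z\theta^4\ll1$ for the typical scattering angle $\theta=\sigma^{2/\alpha}/k$. The condition $\fm\ll1$ says that little phase accumulates over one large eddy or one beam width, whichever is shorter.

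The scaling of \cite{FS} is $k\to\infty$ with $\sigma$ fixed. Then $\ff$ and $\fm$ tend to zero uniformly in the inner and outer scales. We also let $\sigma$ grow like a power of $k$, which reaches far into the regime of strong scintillation.

Unlike the parabolic equation, \eqref{max} is not an evolution problem in $z$, and a small residual implies a small error only if the medium does not trap waves. The multiplier method of Morawetz \cite{Mo} excludes trapping under pointwise conditions on the radial derivative of $q$; see \cite{PV,GPS} for the Helmholtz equation, \cite{CMS} for Maxwell's equations and \cite{PS} for random coefficients. Such conditions fail for a turbulent medium. We estimate the derivative of $q$ as a random quadratic form instead. The idea of bounding a random potential between resolvents in operator norm goes back to Bourgain \cite{Bo}. The use of the noncommutative Khintchine inequality for this purpose is taken from Black, Drogin and Hern\'andez \cite{BDH}. Here the medium is not a small perturbation of free space, so we apply the inequality twice: first inside the Morawetz identity for the large eddies, and then to the small eddies, relative to the operator that contains the large ones.

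\section{Formulation and main results}

We write $\|\cdot\|$ for $L^2$ norms and operator norms, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $D=-i\nabla_x$. The incident profile $F:\R^2\to\C^2$ is a fixed Schwartz function with $\|F\|=1$. Constants $c,C>0$ may depend on $H,K,\chi,F$ and on the exponent $\gamma$ below. They do not depend on $k,\sigma,\eta$, or otherwise on $a$. We always take $k$ larger than such a constant.

\subsection{Scattering formulation}

For $U=(E,B)$ let $\cM U=(i\curl B,-i\curl E)$ and $\Pi U=(E,0)$. The operator $\cM$ is self-adjoint on $L^2(\R^3;\C^6)$, and its symbol $\cM(\zeta)$ has eigenvalues $0,\pm|\zeta|$. Equation \eqref{max} reads $PU=0$, where
\[
P=P_0-b\Pi,\qquad P_0=\cM-k,\qquad b=kq .
\]
Let $\varpi(X)=\langle X/k\rangle^{-1}$. For $\lambda=k+i\mu$ with $\mu>0$,
\[
(P_0-i\mu)^{-1}=(\cM+\lambda+\lambda^{-1}\nabla\dv)(-\Delta-\lambda^2)^{-1}.
\]
The limiting absorption principle \cite{Ag} states that $\varpi(-\Delta-\lambda^2)^{-1}\varpi$ converges in norm from $L^2$ to $H^2$ as $\mu\downarrow0$. Hence $\varpi(P_0-i\mu)^{-1}\varpi$ converges in norm to $\varpi R_0\varpi$, where $R_0$ is the outgoing free resolvent.

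Fix a smooth function $\varphi$ equal to $1$ for $|p|\le1/4$ and to $0$ for $|p|\ge1/2$. The free forward beam with profile $F$ is the solution $\cH F=(E,B)$ of $P_0U=0$ given by
\begin{equation}\label{herg}
E=\int e^{ip\cdot x+iZ\sqrt{k^2-|p|^2}}\Big(\hat F(p),-\frac{p\cdot\hat F(p)}{\sqrt{k^2-|p|^2}}\Big)\varphi(p/k)\frac{dp}{(2\pi)^2},\qquad B=\frac{\curl E}{ik}.
\end{equation}
The incident field is $\Uin=\cH F$. The scattering problem is to find $U\in L^2_{\rm loc}$ such that
\begin{equation}\label{LS}
U=\Uin+R_0\,b\Pi U .
\end{equation}
This is the usual integral form of \eqref{max} with the Silver--M\"uller radiation condition on $U-\Uin$.

For $u\in\C^2$ let $Ju=(-u_2,u_1)$, and let $\bj u=((u,0),(Ju,0))\in\C^6$. This is the amplitude of a plane wave with polarization $u$ travelling along the axis.

\subsection{The white-noise model}

We build the Brownian field from the same noise as the medium:
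\begin{equation}\label{W}
W(z,x)=k^{1/2}\int\Big(\int_0^ze^{ik\xi s}ds\Big)(e^{ip\cdot x}-1)\,a(p,0)\,\hat w(d\zeta).
\end{equation}
For $z,z'\ge0$ its covariance is
\[
2\pi\min(z,z')\int(e^{ip\cdot x}-1)(e^{-ip\cdot x'}-1)\Phi(p,0)\,dp .
\]
As in \cite{FS}, the phase along the axis has been factored out. Here that phase is
\[
\vartheta(z)=\sigma k^{1/2}\int_0^z\chi_0(s)V(0,ks)\,ds .
\]
The It\^o--Schr\"odinger equation, in Stratonovich form, is
\begin{equation}\label{ito}
d\Psi=\tfrac i2\Delta_x\Psi\,dz+i\sigma\chi_0(z)\Psi\circ dW,\qquad\Psi(0)=F .
\end{equation}
We also need the equation with the next term of the dispersion relation,
\begin{equation}\label{itos}
d\Psi^\sharp=-i\omega(D)\Psi^\sharp dz+i\sigma\chi_0(z)\Psi^\sharp\circ dW,\qquad\Psi^\sharp(0)=F,\qquad
\omega(p)=\frac{|p|^2}2+\frac{|p|^4}{8k^2}.
\end{equation}
There is no noise outside $0<z<1$, so both equations make sense for all real $z$.

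The solutions are defined by removing cutoffs. For $0<\kappa<1\le N$, restrict the integral \eqref{W} to $\kappa\le|p|\le N$. The noise is then $\sum_jw_j(x)W^j(z)$, with independent Brownian motions $W^j$ and real functions $w_j$ such that every sum $\sum_j|\partial^\beta w_j|^2$ is bounded. The resulting linear equations have unique solutions $\Psi_{\kappa,N}$, $\Psi^\sharp_{\kappa,N}$, which are Schwartz functions of $x$ with unit norm. We write $W_N$ for \eqref{W} restricted to $|p|\le N$.

\begin{lemma}\label{l:ito}
Let $\psi$ stand for $\Psi$ or $\Psi^\sharp$. The limits $\psi_N=\lim_{\kappa\to0}\psi_{\kappa,N}$ and $\psi=\lim_{N\to\infty}\psi_N$ exist in mean square in $L^2(\R^2)$, uniformly in $z$. They have the following properties.
\begin{enumerate}
\item[(a)] $\IE\|\psi(z)-\psi_N(z)\|^2\le C\sigma^2N^{-\alpha}$.
\item[(b)] If $\sigma^{2/\alpha}\le N\le k$, then
$\IE\sup_{|z|\le3}\|(x/N)^\beta(\nabla/N)^{\beta'}\psi_N\|^n\le C_{\beta,\beta',n}$ for all $\beta,\beta',n$.
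\item[(c)] With $I_N=\sigma\int_0^z\chi_0\,dW_N$, the function $e^{-iI_N}\Psi_N^\sharp$ is $C^1$ in $z$, and its derivative is $-ie^{-iI_N}\omega(D)\Psi_N^\sharp$.
\item[(d)] Let $p_s$ be the symmetric pure jump process with independent increments whose jump intensity is $\chi_0(s)^2ds\,\nu(dp)$, where $\nu(dp)=2\pi\sigma^2\Phi(p,0)dp$, and let $p_0$ have density $(2\pi)^{-2}|\hat F|^2$. Then
\begin{equation}\label{exact}
\IE\|\Psi^\sharp(z)-\Psi(z)\|^2=2\,\IE\Big[1-\cos\Big(\frac1{8k^2}\int_0^z|p_s|^4ds\Big)\Big].
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We first prove (b) for $\psi=\psi_{\kappa,N}$, uniformly in $\kappa$. Let $\|\psi\|_m^2=\sum\|O\psi\|^2$, summed over the operators $O=(x/N)^\beta(\nabla/N)^{\beta'}$ with $3|\beta|+|\beta'|\le m$. For $\beta\ne0$, the operator $N^{-|\beta|}(\partial^\beta\omega)(D)$ is a polynomial in $D/N$ of degree at most $3$ with bounded coefficients. Hence $\|[\omega(D),O]\psi\|\le C\|\psi\|_m$, and the same holds for $\Delta$. For $\beta\neq0$ we also have
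\[
\sigma^2\sum_j|(\nabla/N)^\beta w_j(x)|^2\le C\sigma^2\int_{|p|\le N}(|p|/N)^2|p|^{-2-\alpha}dp\le C\sigma^2N^{-\alpha}\le C .
\]
In It\^o's formula for $\|O\psi\|^2$, the noise contributes the drift
\[
\sigma^2\chi_0^2\sum_j\Big(\|[O,w_j]\psi\|^2-\re\langle[[O,w_j],w_j]\psi,O\psi\rangle\Big)
\]
and the martingale term $2\sigma\chi_0\sum_j\re\langle i[O,w_j]\psi,O\psi\rangle dW^j$. So $\|\psi\|_m^2$ has drift at most $C\|\psi\|_m^2$ in absolute value, and quadratic variation at most $C\|\psi\|_m^4dz$. The Burkholder and Gronwall inequalities give (b). For other values of $N$ the same bounds hold with constants depending on $N$ and $\sigma$.

Next let $\psi,\psi'$ solve the same equation with two truncated amplitudes $a,a'$. By It\^o's formula, $\|\psi-\psi'\|^2$ is a martingale plus the integral of
\[
2\pi\sigma^2\chi_0^2\,\re\Big\langle\psi,\Big(\int|e^{ip\cdot x}-1|^2|a-a'|^2(p,0)\,dp\Big)\psi'\Big\rangle .
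\]
Therefore
\begin{equation}\label{stab}
\IE\|\psi-\psi'\|^2\le C\sigma^2\int_{|p|>1}|a-a'|^2dp+C\sigma^2\sup_{0\le z\le1}\IE\big[\|x\psi\|\,\|x\psi'\|\big]\int_{|p|\le1}|p|^2|a-a'|^2dp .
\end{equation}
This gives the limit $\kappa\to0$. Applied to two values of $N$ with the same $\kappa$, it gives the limit $N\to\infty$ and (a). By the maximal inequality and interpolation with the moment bounds, the convergence as $\kappa\to0$ holds in probability in every Schwartz seminorm, uniformly for $|z|\le3$. Thus (b) passes to the limit. So does (c), which for $\kappa>0$ is the Stratonovich chain rule.

For (d), take both cutoffs in place. Replacing $e^{ip\cdot x}-1$ by $e^{ip\cdot x}$ in \eqref{W} multiplies both solutions by the same phase. It\^o's formula then shows that $\varrho=(2\pi)^{-2}\IE[\hat\Psi^\sharp\cdot\overline{\hat\Psi}]$ solves
\[
\partial_z\varrho(p)=-\frac{i|p|^4}{8k^2}\varrho(p)+\chi_0^2\int_{\kappa\le|p'|\le N}\big(\varrho(p-p')-\varrho(p)\big)\nu(dp').
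\]
The Feynman--Kac formula gives \eqref{exact} for the truncated jump process. That process converges to $p_s$ uniformly in probability as the cutoffs are removed.
\end{proof}

\subsection{Main assumptions and theorems}

Fix $\gamma\in(0,1/4]$.

\begin{assumption}\label{a1}
The medium is given by \eqref{q} and \eqref{V}, with $a$ as in \eqref{spec}.
\end{assumption}

\begin{assumption}\label{a2}
$\fm\le k^{-\gamma}$ and $\ff\le k^{\gamma/16}$.
\end{assumption}

We measure the error on $\cD=\{(z,x):|z|\le2,\ |x|\le k\}$. This set contains the whole medium, together with free space in front of it and behind it. Given an event $\Omega$, put
\[
\err(\psi)^2=\IE\Big[1_\Omega\int_{\cD}\big|U(x,kz)-e^{i(k^2z+\vartheta(z))}\,\bj\psi(z,x)\big|^2dx\,dz\Big].
\]
The beam itself has norm of order one on $\cD$.

\begin{theorem}\label{t1}
Under Assumptions \ref{a1} and \ref{a2} there is an event $\Omega$, with $\IP(\Omega^c)\le C_nk^{-n}$ for every $n$, such that the following holds.
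\begin{enumerate}
\item[(i)] On $\Omega$ the problem \eqref{LS} has exactly one solution, and
\begin{equation}\label{nontrap}
\sup_{0<\mu\le1/k}\|\varpi(P-i\mu)^{-1}\varpi\|\le Ck .
\end{equation}
\item[(ii)] $\err(\Psi^\sharp)\le Ck^{-\gamma/8}$ and $\err(\Psi)\le C(\ff+k^{-\gamma/8})$.
\end{enumerate}
\end{theorem}

The bound \eqref{nontrap} has the same order as in empty space. The error in (ii) involves all six components of the field and the region $z<0$, so it controls depolarization and backscattering as well.

\begin{corollary}\label{c1}
Fix $\sigma$. Let $a=a_k$ satisfy Assumption \ref{a1} with fixed $K$ and arbitrary $\eta=\eta_k\in[0,1]$, and suppose that $a_k(p,0)\to a_\infty(p)$ almost everywhere. Then
\[
1_\Omega1_{\cD}\,e^{-i(k^2z+\vartheta(z))}U(x,kz)\longrightarrow\bj\Psi(z,x)\qquad(k\to\infty)
\]
in law, in the norm topology of $L^2([-2,2]\times\R^2)$, where $\Psi$ solves \eqref{ito} with amplitude $a_\infty$.
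\end{corollary}

For \eqref{vk} one may therefore let $\eta\to0$ and $\rho\to\infty$ at any rates, or set $\eta=0$ and $\rho=\infty$ from the start. For $H=1/3$ the limit is always the model whose noise has structure function $c|x-x'|^{5/3}$.

The second theorem gives the exact order of the error.

\begin{theorem}\label{t2}
Suppose in addition that $y\ell\le k^{-\gamma}\min(\ff,1)$. Then $\Omega$ can be chosen so that
\[
\err(\Psi^\sharp)\le Ck^{-\gamma/8}\min(\ff,1),\qquad\err(\Psi)\le C\min(\ff,1).
\]
If moreover
\begin{equation}\label{rough}
\int_{|p|\ge\sqrt k}\Phi(p,0)\,dp\ge K^{-1}k^{-\alpha/2},
\end{equation}
then $\err(\Psi)\ge c\min(\ff,1)$.
\end{theorem}

If $\eta>0$ is fixed and $\gamma\le(1-2H)/5$, the conditions on $\fm$ and $y\ell$ follow from $\ff\le k^{\gamma/16}$ for large $k$. Condition \eqref{rough} holds for \eqref{vk}, with a suitable $K$, whenever $\rho\ge\sqrt k$. For $H=1/3$ we then have, throughout this range,
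\[
\err(\Psi)\asymp\min\big\{1,\ \sigma\,(k_0L_z)^{-5/24}\big\}.
\]
So the error of the It\^o--Schr\"odinger model tends to zero exactly when $\sigma^2\ll(k_0L_z)^{5/12}$. At this threshold, and for a power of $k$ beyond it, the field is described by \eqref{itos} instead.

A joint paraxial and white-noise limit was obtained by Bailly, Clouet and Fouque \cite{BCF} for layered media. Garnier and S\o lna treated three-dimensional media, for acoustic waves in \cite{GS09a} and for electromagnetic waves in \cite{GS09b}. Gomez and Pinaud \cite{GP} obtained a fractional white-noise limit for media with long-range dependence. In these works the medium is a rescaling of one fixed random field, and convergence holds in law or for moments, without a rate. Within the parabolic approximation, Fannjiang \cite{Fa} treated turbulent spectra at the level of the Wigner distribution. To our knowledge, Theorems \ref{t1} and \ref{t2} give the first error estimates for the white-noise model against the full wave equation in a medium with unbounded inertial range.

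The papers just cited, like \cite{FS}, admit non-Gaussian media, and we do not. We do not claim that the condition on $\fm$ is necessary or that the exponent $\gamma/8$ is optimal. The lower bound concerns the field in a given realization of the medium. Particular statistics may be predicted correctly in a larger range.

\section{Proof of Theorems \ref{t1} and \ref{t2}}

\subsection{Splitting of the medium}

For $N\ge1$ put
\[
\delta=\sigma N^{-\alpha/2},\qquad \cE=\delta+y\min\{N,\ \ell(1+N^2/k)\}+N/k .
\]

For Theorem \ref{t1}, and for Theorem \ref{t2} when $\ff\ge1$, choose $N=k^{\gamma/4}\sigma^{2/\alpha}$. Then $\delta=k^{-\alpha\gamma/8}$ and $N^2/k=k^{\gamma/2}\ff^{4/\alpha}\le k^{3\gamma/4}$. The middle term of $\cE$ is at most $2k^{3\gamma/4}\fm\le2k^{-\gamma/4}$. Hence
\begin{equation}\label{E1}
\cE\le Ck^{-\alpha\gamma/8}.
\end{equation}

For Theorem \ref{t2} when $\ff<1$, choose $N=k^{1/2+\gamma/4}$. Then $\delta=\ff k^{-\alpha\gamma/8}$. Since $y\ell\ge k^{-1/2}$, the other two terms add up to at most $3k^{\gamma/2}y\ell$. Hence
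\begin{equation}\label{E2}
\cE\le C\ff\,k^{-\alpha\gamma/8}.
\end{equation}

In both cases $\sigma^{2/\alpha}\le N\le k^{3/5}$. We shall often use the inequalities
\begin{equation}\label{small}
y,\quad y\min(\ell,N),\quad yN^2/k,\quad N^6/k^4\ \le\ \cE,\qquad\qquad y\ge k^{-1/2},\qquad\delta N\ge1 .
\end{equation}

Split $V=V_<+V_>$, where $V_<$ is the part of \eqref{V} with $|p|\le N$ and $|\xi|\le N$. The two parts are independent, $V_<$ is smooth, and $V_>$ and $\nabla V_<$ are stationary. Define $q_<$, $b_<$, $b_>$, $\vartheta_<$ accordingly, and let $P_<=P_0-b_<\Pi$. Let $\cB_k=\{|X|\le k\}$.

An event has \emph{overwhelming probability} if its complement has probability at most $C_nk^{-n}$ for every $n$. We write $\Xi\prec t$ if, for every $\epsilon>0$, the event $\Xi\le k^\epsilon t$ has overwhelming probability. By \eqref{E1}, a quantity $\prec\cE$ is $o(1)$ with overwhelming probability.

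Suprema of Gaussian fields are estimated by the Dudley and Borell inequalities \cite{Ad}, in the following form. Suppose that a centered Gaussian field on a unit box has variance at most $v^2$, and mean square increments at most $k^Cv^2|X-X'|^c$. Then its modulus exceeds $v(C\sqrt{\log k}+t)$ somewhere in the box with probability at most $2e^{-t^2/2}$. The fields to which we apply this all have such increments. Summing over boxes, we find that the supremum over a set of diameter $O(k)$ is $\prec v$. The same is true on $[-3,3]\times\R^2$ after division by $\langle x/N\rangle$.

For instance, \eqref{spec} gives $\IE V_<(X)^2\le C\ell^{2H}\langle X/k\rangle^2$ and $\IE|\nabla^jV_<|^2\le C_jN^{2j-2H}$ for $j\ge1$. Hence
\begin{equation}\label{bsup}
\|\nabla^jb_<\|_\infty\prec yN^j,\qquad j\ge0 .
\end{equation}

\subsection{Stability}

Let $\Pf$ be the spectral projection of $P_0$ on $\{|P_0|>k/2\}$. Then $1-\Pf$ is a Fourier multiplier supported in $|\zeta|\le3k/2$.

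\begin{lemma}\label{l:nck}
Let $\sA\ge0$ be a non-random operator on $L^2(\R^3;\C^6)$ and let $1\le\sa\le k$. Suppose that
\begin{equation}\label{hyp}
\|\sA\|\le\sa,\qquad\|\Pf\sA^{1/2}\|^2\le k^{-1},\qquad\|1_{\cB}\sA^{1/2}\|^2\le r+k^{-1}
\end{equation}
for every $r>0$ and every ball $\cB$ of radius $r$ which meets $\cB_k$. Let $g$ be a non-random matrix function supported in $\cB_k$, with $|g|\le1$. Then, uniformly in $\sA$ and $g$,
\[
\|\sA^{1/2}gV_>\sA^{1/2}\|\prec\sa^{1/2}N^{-\alpha/2},\qquad
\|\sA^{1/2}g\,(\partial_jV_<)\sA^{1/2}\|\prec\sa^{1/2}N^{1-\alpha/2},\quad j=1,2,3 .
\]
\end{lemma}

\begin{proof}
Let $G$ be $V_>$ or $\partial_jV_<$, and let $\phi$ be its spectral density. Put $\sv=N^{-\alpha}$ in the first case and $\sv=N^{2-\alpha}$ in the second. By \eqref{spec}, and because $0<H<1/2$ and $N\le k$,
\begin{equation}\label{dyad}
\sum_{M\in2^{\mathbb Z}}M^3(M^{-1}+k^{-1})\sup_{M/2\le|\zeta|\le M}\phi(\zeta)\le C\sv .
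\end{equation}
In particular $\IE G^2\le Ck\sv$.

Let $S=\sA^{1/2}$, $S''=\Pf S$ and $S'=S-S''$. Each of these three operators satisfies $\|1_{\cB}\,\cdot\,\|^2\le4(r+k^{-1})$. We decompose
\[
S^*gGS=S^*gGS'+S'^*gGS''+S''^*gGS''.
\]
The last term has norm at most $k^{-1}\sup_{\cB_k}|G|\prec(\sv/k)^{1/2}$, which is acceptable. Let $\Xi=S_1^*gGS_2$ be one of the other two terms. It contains the factor $1-\Pf$, so its Hilbert--Schmidt norm satisfies
\begin{equation}\label{HS}
\IE\|\Xi\|_{HS}^2\le C\sa^2k^6\,\IE G^2\le Ck^8\sa\sv .
\end{equation}

For $f\in L^2$ we have
\[
\IE\|S_1^*gGf\|^2=\int\phi(\zeta)\,\|S_1^*ge^{i\zeta\cdot X}f\|^2d\zeta .
\]
The Fourier transform of the indicator of a ball of radius $1/M$ has modulus at least $cM^{-3}$ for $|\zeta|\le M$. Plancherel's theorem in the center $X_0$ of the ball therefore gives
\[
\int_{|\zeta|\le M}\|S_1^*ge^{i\zeta\cdot X}f\|^2d\zeta\le CM^6\int\|S_1^*g1_{\cB(X_0,1/M)}f\|^2dX_0\le CM^3(M^{-1}+k^{-1})\|f\|^2 .
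\]
With \eqref{dyad} this yields $\|\IE\,\Xi^*\Xi\|\le C\sa\sv$. In the same way $\|\IE\,\Xi\Xi^*\|\le C\sa\sv$.

The noncommutative Khintchine inequality \cite{LP,Pi} states that a series $\Xi$ of Hilbert--Schmidt operators with independent real standard Gaussian coefficients satisfies
\[
\IE\tr(\Xi^*\Xi)^n\le C_n\big[\tr(\IE\,\Xi^*\Xi)^n+\tr(\IE\,\Xi\Xi^*)^n\big],\qquad n\in\mathbb N .
\]
By \eqref{HS} the right side is at most $C_nk^8(\sa\sv)^n$. Since $n$ is arbitrary, $\|\Xi\|\prec(\sa\sv)^{1/2}$.
\end{proof}

We first apply the lemma to $A_0=(y^2+P_0^2)^{-1/2}$. Clearly $\|A_0\|\le1/y$ and $\|\Pf A_0\|\le2/k$. If $f$ is supported in a ball of radius $r$, then
\[
\int_{|\zeta|=t}|\hat f|^2dS\le Cr\|f\|^2\qquad\text{for all }t>0 .
\]
To see this, cover the sphere by six graphs of bounded slope over the coordinate planes, and use Cauchy--Schwarz in one variable and Plancherel in the other two. Integrating in $t$, we get
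\begin{equation}\label{A0loc}
\|1_{\cB}A_01_{\cB}\|\le C(r\log k+k^{-1}).
\end{equation}
Thus $A_0/(C\log k)$ satisfies \eqref{hyp} with $\sa=1/y$. For every non-random matrix function $g$ with $|g|\le C$ on $\cB_k$, it follows that
\begin{equation}\label{form}
\|A_0^{1/2}g\,(\partial_jb_<)A_0^{1/2}\|\prec\sigma k^{-1/2}y^{-1/2}N^{1-\alpha/2}+k^{-1}\le2\,\delta N(ky)^{-1/2}.
\end{equation}
The term $k^{-1}$ accounts for the derivative of $\chi(X/k)$.

\begin{proposition}\label{p:mor}
The following holds on an event of overwhelming probability determined by $V_<$. For all $\lambda=s+i\mu$ with $|s|\le y$ and $0<\mu\le1/k$,
\begin{equation}\label{mor1}
\|\varpi(P_<-\lambda)^{-1}\varpi\|\le Ck .
\end{equation}
If $\mu=1/k$, and $\cB$ is a ball of radius $r\ge1/k$ which meets $\cB_k$, then
\begin{equation}\label{mor2}
\|1_{\cB}(P_<-\lambda)^{-1}\|^2\le Ckr .
\end{equation}
\end{proposition}

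\begin{proof}
The bound \eqref{mor2} is trivial for $r\ge k$. Choose a non-random family of at most $k^C$ balls $\cB(X_0,r)$, including $\cB_k$, such that each of the remaining balls lies in a member of comparable radius. To each member associate the vector field
\[
m(X)=\frac{X-X_0}{r+|X-X_0|}.
\]
Fix a small $\epsilon>0$. We work on the event where \eqref{bsup} for $j=0,1$, and \eqref{form} for all the weights $g=\varpi^{-2}m_j\Pi$, hold with a factor $k^\epsilon$. On this event $|b_<|\le1$ and $|\nabla b_<|\le k$.

\emph{Step 1: removing the divergence of the source.} Let $(P_<-\lambda)U=f$ with $U,f\in L^2$. Let $\PL$ be the orthogonal projection on pairs of gradients, that is, on $\ker\cM$. Its symbol is homogeneous of degree zero, so Hardy's inequality in $\zeta$ gives $\||X|\PL f\|\le C\||X|f\|$. A Neumann series therefore produces $U_L\in\ker\cM$ with
\[
(k+\lambda)U_L+\PL b_<\Pi U_L=\PL f .
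\]
The field $U'=U+U_L$ solves $(P_<-\lambda)U'=f'$, where $f'=f-(k+\lambda+b_<\Pi)U_L$ is divergence free. Moreover
\begin{equation}\label{UL}
k\|U_L\|+\|f'\|\le C\|f\|,\qquad\|\varpi^{-1}f'\|\le C\|\varpi^{-1}f\| .
\end{equation}

Write $U'=(E,B)$, $k_1=k+s+b_<$ and $k_2=k+s$. Taking the divergence of the equation gives $\dv B=0$ and $\dv((k_1+i\mu)E)=0$. Hence $|\dv E|\le C|E|$ and $|\dv(k_1E)|\le C\mu|E|$. In particular $U'\in H^1(\R^3)$.

\emph{Step 2: the momentum identity.} Consider the Maxwell stress tensor
\[
\cT_{ij}=\tfrac12(k_1|E|^2+k_2|B|^2)\delta_{ij}-\re(k_1E_i\bar E_j+k_2B_i\bar B_j).
\]
Its divergence is
\[
\dv\cT=\tfrac12|E|^2\nabla b_<+\re\big[k_1\bar E\times\curl E+k_2\bar B\times\curl B-\bar E\dv(k_1E)\big].
\]
With $(f_E,f_B)=f'+i\mu U'$, the equations read $\curl E=i(k_2B+f_B)$ and $\curl B=-i(k_1E+f_E)$. The terms containing $k_1k_2$ drop out, because $\bar E\times B-\bar B\times E$ is real. So
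\[
\big|\dv\cT-\tfrac12|E|^2\nabla b_<\big|\le Ck\big(|f'||U'|+\mu|U'|^2\big).
\]
Since $P_<$ is self-adjoint, we also have $\mu\|U'\|^2\le\int|f'||U'|$.

Write $m=h(t)n$, where $t=|X-X_0|$, $n=(X-X_0)/t$ and $h(t)=t/(r+t)$. Then $h/t\ge h'$ and
\[
\cT:\nabla m=\tfrac12h'\,(k_1|E|^2+k_2|B|^2)+(h/t-h')(k_1|E\cdot n|^2+k_2|B\cdot n|^2)\ge ckh'|U'|^2 .
\]
From $\int\cT:\nabla m=-\int m\cdot\dv\cT$ we obtain
\[
\int\frac{r|U'|^2}{(r+|X-X_0|)^2}\le C\int|f'||U'|+\frac Ck\Big|\int(m\cdot\nabla b_<)|E|^2\Big| .
\]

\emph{Step 3: the gradient term.} The equation for $U'$ and the bound $|\nabla\varpi|\le\varpi/k$ give
\[
\|A_0^{-1/2}\varpi U'\|^2\le\|\varpi U'\|\,\|A_0^{-1}\varpi U'\|\le\|\varpi U'\|\big(Ck^\epsilon y\|\varpi U'\|+\|f'\|\big).
\]
Now apply \eqref{form}. Note that $y\,\delta N(ky)^{-1/2}=\delta(yN^2/k)^{1/2}\le\cE$ and that $ky\ge1$. The result is
\begin{equation}\label{mor3}
\int\frac{r|U'|^2}{(r+|X-X_0|)^2}\le C\int|f'||U'|+Ck^{2\epsilon}\cE\big(k^{-1}\|\varpi U'\|^2+\|\varpi U'\|\|f'\|\big),
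\end{equation}
and $k^{2\epsilon}\cE=o(1)$ if $\epsilon$ is small.

For the ball $\cB_k$, the left side of \eqref{mor3} is at least $ck^{-1}\|\varpi U'\|^2$. This gives $\|\varpi U'\|\le Ck\|\varpi^{-1}f'\|$, and \eqref{mor1} follows from \eqref{UL}. If $\mu=1/k$, then $\|U'\|\le k\|f'\|$, so the right side of \eqref{mor3} is at most $Ck\|f\|^2$. This and \eqref{UL} give \eqref{mor2}.
\end{proof}

We now add the small eddies. Put $T(\mu)=\varpi(P-i\mu)^{-1}\varpi$, and define $T_<(\mu)$ and $T_0(\mu)$ in the same way from $P_<$ and $P_0$.

\begin{proposition}\label{p:stab}
With overwhelming probability, $T(\mu)$ and $T_<(\mu)$ are bounded by $Ck$ for $0<\mu\le1/k$, and they have norm limits $T=\varpi R\varpi$ and $T_<=\varpi R_<\varpi$ as $\mu\downarrow0$. On the same event, \eqref{LS} and its analogue for $b_<$ have the unique solutions
\[
U=\Uin+Rb\Pi\Uin,\qquad U_<=\Uin+R_<b_<\Pi\Uin .
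\]
Moreover
\begin{equation}\label{st}
\|T_<A_0^{-1/2}\|\prec ky^{1/2},\qquad\|\varpi(U-U_<)\|\prec k^{1/2}\delta .
\end{equation}
\end{proposition}

\begin{proof}
Let $A=(k^{-2}+P_<^2)^{-1/2}$, so that $\|A\|\le k$. We check the other two conditions in \eqref{hyp} on the event of Proposition \ref{p:mor}.

For real $t$,
\[
(k^{-2}+t^2)^{-1/2}\le C\int_{-y}^y\frac{k^{-1}}{(t-s)^2+k^{-2}}\,\frac{ds}{|s|+k^{-1}}+C(y^2+t^2)^{-1/2}.
\]
By \eqref{bsup}, $y^2+P_0^2\le Ck^{2\epsilon}(y^2+P_<^2)$ as quadratic forms. Operator monotonicity then gives $(y^2+P_<^2)^{-1/2}\le Ck^\epsilon A_0$. Using \eqref{mor2} and \eqref{A0loc} we conclude that
\[
\|1_{\cB}A1_{\cB}\|\le k^{2\epsilon}(r+k^{-1}).
\]

Next, for $\|f\|=1$ put $f_1=P_0^{-1}\Pf f$. Then $\|f_1\|\le2/k$, $\|P_<f_1\|\le2$ and $\Pf f=P_<f_1+b_<\Pi f_1$. We have
\[
\|A^{1/2}P_<f_1\|^2\le\|f_1\|\|P_<f_1\|\le4/k,\qquad\|A^{1/2}b_<\Pi f_1\|^2\le4/k .
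\]
Hence $\|A^{1/2}\Pf\|^2\le C/k$.

So $k^{-2\epsilon}A$ satisfies \eqref{hyp} with $\sa=k$. It is independent of $V_>$. We apply Lemma \ref{l:nck} conditionally on $V_<$. Since $\epsilon$ is arbitrary, we get
\begin{equation}\label{Xi}
\|\Xi\|\prec\sigma k^{-1/2}k^{1/2}N^{-\alpha/2}=\delta,\qquad\text{where }\ \Xi=A^{1/2}\varpi^{-2}b_>\Pi A^{1/2}.
\end{equation}

By \eqref{mor1}, the operator
\[
P_<T_<(\mu)=\varpi^2+i\mu T_<(\mu)+[\cM,\varpi]\varpi^{-1}T_<(\mu)
\]
has norm at most $C$. The same is true of $P_<T_<(\mu)^*$. Thus $A^{-1}T_<(\mu)$ and $T_<(\mu)A^{-1}$ are bounded by $C$. By the three lines theorem, $T_<(\mu)=A^{1/2}\Theta A^{1/2}$ with $\|\Theta\|\le C$. Iterating the resolvent identity gives
\[
T(\mu)=A^{1/2}\Theta\sum_{n\ge0}(\Xi\Theta)^nA^{1/2},
\]
and the series converges by \eqref{Xi}. Hence $\|T(\mu)\|\le Ck$ and $\sup_\mu\|T(\mu)-T_<(\mu)\|\prec k\delta$. Also $\sup_\mu\|A_0^{-1}T_<(\mu)^*\|\prec ky$ by \eqref{bsup}. Interpolating with $\|T_<(\mu)^*\|\le Ck$ gives the first bound in \eqref{st}, uniformly in $\mu$.

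With $\tilde b=\varpi^{-2}b\Pi$, the inverse of $1-T_0(\mu)\tilde b$ is $1+T(\mu)\tilde b$, which is bounded uniformly in $\mu$. Since $T_0(\mu)$ converges in norm, $1-\varpi R_0\varpi\tilde b$ is invertible, and $T(\mu)=(1-T_0(\mu)\tilde b)^{-1}T_0(\mu)$ converges in norm. This proves the assertions about \eqref{LS}. The argument for $b_<$ is identical.

Finally, let $\tau$ be a smooth cutoff equal to $1$ on $\cB_k$ and supported in $|X|\le2k$, with $|\nabla\tau|\le C/k$. From $\tau\Uin=RP(\tau\Uin)$ we get
\[
U=(1-\tau)\Uin+R[\cM,\tau]\Uin ,
\]
and likewise for $U_<$. The norm of $\Uin$ on each plane $Z=\text{const}$ is at most $C$, so $\|\varpi^{-1}[\cM,\tau]\Uin\|\le Ck^{-1/2}$. The second bound in \eqref{st} follows.
\end{proof}

This proves part (i) of Theorem \ref{t1}.

\subsection{Identification of the limit}

We turn $\Psi^\sharp_N$ into an approximate solution of $P_<U=0$. In this subsection $\nabla$ and $\Delta$ act on $x$, and $|z|\le3$.

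Two classes of random functions keep track of sizes. We write $u\in\cS(t)$ if
\[
\sup_z\|(x/N)^\beta(\nabla/N)^{\beta'}u(z)\|\prec t\qquad\text{for all }\beta,\beta'.
\]
We write $g\in\cC(t)$ if for each $\beta$ there is an $n$ such that
\[
\sup_{z,x}\,\langle x/N\rangle^{-n}|(\nabla/N)^\beta g|\prec t .
\]
In either class a derivative $\nabla$ costs a factor $N$. Also $\cC(t)\cC(t')\subset\cC(tt')$ and $\cC(t)\cS(t')\subset\cS(tt')$. By Lemma \ref{l:ito}(b), $\Psi_N^\sharp\in\cS(1)$.

Put
\[
Q(z,x)=\tfrac12kb_<(x,kz),\qquad\Lambda=ky,\qquad\cL=\partial_z+i\omega(D)-iQ .
\]
By \eqref{bsup}, $\partial_z^jQ\in\cC(\Lambda(kN)^j)$.

The first step replaces the white noise by the true medium. It combines a change of phase, of the kind used by Doss and Sussmann \cite{Do,Su}, with one corrector.

\begin{proposition}\label{p:env}
There is $u\in\cS(1)$, of class $C^1$ in $z$, which equals $e^{i\vartheta_<}\Psi_N^\sharp$ for $z\notin(0,1)$ and satisfies
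\begin{equation}\label{env}
u-e^{i\vartheta_<}\Psi^\sharp_N\in\cS(\cE),\qquad\cL u\in\cS(yN),\qquad\cL u+i\sum_{j=1}^2(\partial_jQ)h_j\in\cS(\cE).
\end{equation}
The functions $h_j$ vanish for $z\notin(0,1)$. They vanish identically if $N\le\ell(1+N^2/k)$. Otherwise
\begin{equation}\label{h}
h_j\in\cS(y\ell/k),\qquad\partial_zh_j\in\cS\big(y\ell(1+N^2/k)\big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\tilde a(\zeta)=\big(a(\zeta)1_{|\xi|\le N}-a(p,0)\big)1_{|p|\le N}$. Define the real Gaussian fields
\[
Y_j(z,x)=\sigma k^{1/2}\int\frac{e^{ik\xi z}}{(1+ik\xi)^j}(e^{ip\cdot x}-1)\,\tilde a(\zeta)\,\hat w(d\zeta),\qquad j=1,2 .
\]
They satisfy $\partial_zY_2=Y_1-Y_2$ and
\begin{equation}\label{dY}
dY_1=-Y_1dz+\sigma k^{1/2}\big(V_<(x,kz)-V_<(0,kz)\big)dz-\sigma\,dW_N .
\end{equation}

Put $t=\eta+|p|$, which is at most $2N$ on the support of $\tilde a$. Evenness in $\xi$ and \eqref{spec} give $|\tilde a|\le Ct^{-H-3/2}\min(1,\xi^2/t^2)$. Hence
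\[
k\int\frac{|\tilde a|^2}{|1+ik\xi|^{2j}}\,d\xi\le Ct^{-2H-3}\min\big(1,(kt)^{1-2j}\big).
\]
Integration against $\sigma^2|p|^2dp$ gives $\IE|\nabla Y_1|^2\le C\sigma^2k^{-1}\ell^{2H}=Cy^2$ for all $\eta\in[0,1]$. If $\eta\ge1/k$, so that $\eta=1/\ell$, we find in the same way
\[
\IE Y_1^2\le Cy^2\ell^2,\qquad\IE|\nabla Y_2|^2\le Cy^2\ell^2/k^2,\qquad\IE|\nabla^2Y_2|^2\le Cy^2/k^2 .
\]
Each further derivative costs at most $N$, and $Y_1(z,0)=0$. Therefore
\begin{equation}\label{Y1}
\nabla Y_1\in\cC(y),\qquad Y_1\in\cC(y\min(\ell,N)),
\end{equation}
and, when $\ell<N$,
\begin{equation}\label{Y2}
\nabla Y_2\in\cC(y\ell/k),\qquad\nabla^2Y_2\in\cC(y/k).
\end{equation}

Set $u_0=e^{i\vartheta_<+i\chi_0Y_1}\Psi_N^\sharp$. By \eqref{Y1} it differs from $e^{i\vartheta_<}\Psi_N^\sharp$ by an element of $\cS(\cE)$. By \eqref{dY}, the phase $\vartheta_<+\chi_0Y_1+I_N$ is $C^1$ in $z$. Lemma \ref{l:ito}(c) then gives
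\[
\partial_zu_0=-i\omega(D-\chi_0\nabla Y_1)u_0+i\big[\sigma k^{1/2}\chi_0V_<(x,kz)+(\chi_0'-\chi_0)Y_1\big]u_0 .
\]
We compare this with $\cL$.
\begin{itemize}
\item The function $\chi(x/k,z)-\chi_0(z)$ vanishes for $|x|\le ck$, so it lies in $\cC(N^3/k^3)\subset\cC(1/k)$. Hence $Q-\sigma k^{1/2}\chi_0V_<\in\cC(y)$.
\item The quartic part of $\omega(D)-\omega(D-\chi_0\nabla Y_1)$ maps $\cS(1)$ into $\cS(yN^3/k^2)\subset\cS(y)$.
\item The quadratic part contains $\frac12\chi_0^2|\nabla Y_1|^2\in\cC(y^2)$ and a first order operator.
\end{itemize}
Consequently
\begin{equation}\label{Lu0}
\cL u_0-\cK_1u_0\in\cS(y\min(\ell,N)),\qquad\text{where }\ \cK_j=\chi_0\big(\nabla Y_j\cdot\nabla+\tfrac12\Delta Y_j\big).
\end{equation}
In particular $\cL u_0\in\cS(yN)$. If $N\le\ell(1+N^2/k)$, then $yN\le\cE$ and we take $u=u_0$.

In the other case, $\ell<N$ and $y\ell(1+N^2/k)\le\min(\cE,yN)$. We take
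\[
u=u_0-\cK_2u_0,\qquad h_j=\chi_0(\partial_jY_2)u_0 .
\]
Since $[Q,\cK_2]=-\chi_0\nabla Y_2\cdot\nabla Q$,
\[
\cL u+i\sum_j(\partial_jQ)h_j=(\cL u_0-\cK_1u_0)-(\partial_z\cK_2-\cK_1)u_0-\cK_2\cL u_0-i[\omega(D),\cK_2]u_0 .
\]
By \eqref{Y2}, both $\cK_2$ and $\partial_z\cK_2-\cK_1=(\chi_0'-\chi_0)(\nabla Y_2\cdot\nabla+\frac12\Delta Y_2)$ multiply sizes by $y\ell N/k$. Every term of $[\omega(D),\cK_2]$ carries at least two derivatives of $Y_2$, so this commutator multiplies sizes by $yN^2/k$. The right side is therefore in $\cS(y\ell(1+N^2/k))$.

The bounds \eqref{h} follow from \eqref{Y1}, \eqref{Y2} and $\partial_zu_0\in\cS(N^2+\Lambda)$. Finally $(\partial_jQ)h_j\in\cS(y^2\ell N)\subset\cS(yN)$, which completes the proof of \eqref{env}.
\end{proof}

The second step builds an electromagnetic field from $u$. Let $\nabla^\perp=J\nabla$, and let $\Sigma$ act on $\C^2$-valued functions by
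\[
\Sigma u=\nabla(\nabla\cdot u)-\nabla^\perp(\nabla^\perp\cdot u).
\]
Then $\Sigma^2=\Delta^2$ and $\nabla(\nabla\cdot u)+\nabla^\perp(\nabla^\perp\cdot u)=\Delta u$. Put $v=v_0+v_1$, where
\[
v_0=\frac{(\Sigma-2Q)u}{4k^2},\qquad v_1=-\frac{\Sigma\Delta u+2i(\partial_zQ)u}{8k^4}.
\]
Define $U[u]=e^{ikZ}(E,B)$ by
\[
E=\Big(u+v,\ \frac{i\,\nabla\cdot(u-v)}{k(1+q_<)}\Big),\qquad B=\Big(J(u-v),\ \frac{\nabla^\perp\cdot(u+v)}{ik}\Big).
\]

\begin{proposition}\label{p:max}
We have
\[
e^{-ikZ}U[u]-\bj u\in\cS(N/k),\qquad ik\,e^{-ikZ}P_<U[u]-\bj\cL u\in\cS(\cE).
\]
\end{proposition}

\begin{proof}
We have $v_0\in\cS((N^2+\Lambda)/k^2)$ and $v_1\in\cS((N^4+\Lambda kN)/k^4)$. Thus $v\in\cS((N^2+\Lambda)/k^2)$, which gives the first assertion.

For any vector field, $\curl E=\big(J(\partial_ZE_\perp-\nabla E_3),\ \nabla^\perp\cdot E_\perp\big)$. On amplitudes, $\partial_Z$ acts as $ik+k^{-1}\partial_z$. The two longitudinal components of $P_<U[u]$ vanish by the choice of $E_3$ and $B_3$. The transverse components give
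\[
ik\,e^{-ikZ}P_<U[u]=\big((r_+-r_-,0),\ (J(r_++r_-),0)\big),
\]
where
\begin{align*}
r_+&=\partial_zu-\tfrac i2\Delta u+\tfrac i2\Sigma v-iQ(u+v)+r_0,\\
r_-&=\partial_zv+2ik^2v-\tfrac i2\Sigma u+\tfrac i2\Delta v+iQ(u+v)+r_0,\\
r_0&=\tfrac i2\nabla\Big(\frac{q_<}{1+q_<}\nabla\cdot(u-v)\Big).
\end{align*}
Write $\equiv$ for equality modulo $\cS\big(\Lambda(\Lambda+N^2)/k^2+N^6/k^4\big)$. By \eqref{small}, this class is contained in $\cS(\cE)$.

Since $q_<=2Q/k^2$, each of $r_0$, $Qv$, $\Sigma v_1$, $\Delta v_1$ and $k^{-2}\nabla^2(Qu)$ is $\equiv0$. Hence
\[
r_+\equiv\partial_zu-\frac i2\Delta u+\frac i{8k^2}\Delta^2u-iQu=\cL u .
\]
By \eqref{env}, $\partial_zu-\frac i2\Delta u\in\cS(\Lambda+N^4/k^2)$. Together with $\partial_z^2Q\in\cC(\Lambda k^2N^2)$, this gives $\partial_zv_1\equiv0$ and
\[
\partial_zv_0+\frac i2\Delta v_0\equiv\frac i{4k^2}\Sigma\Delta u-\frac1{2k^2}(\partial_zQ)u=-2ik^2v_1 .
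\]
Since $2ik^2v_0=\frac i2\Sigma u-iQu$, we obtain $r_-\equiv0$.
\end{proof}

The last step imposes the radiation condition and applies the stability estimate.

\begin{proposition}\label{p:comp}
$\big\|U(x,kz)-e^{i(k^2z+\vartheta_<)}\bj\Psi_N^\sharp\big\|_{L^2(\cD,\,dx\,dz)}\prec\cE$.
\end{proposition}

\begin{proof}
We have $u=e^{-iz\omega(D)}F_-$ for $z\le0$ and $u=e^{-iz\omega(D)}F_+$ for $z\ge1$, where $F_-=F$ and $F_+\in\cS(1)$. Let $\tau_-+\tau_0+\tau_+=1$ be a smooth partition of unity in $z$, with $\tau_0$ supported in $[-3,3]$ and $\tau_\pm$ supported in $\{\pm z\ge2\}$. Put
\[
\Uap=\tau_-\cH F_-+\tau_0U[u]+\tau_+\cH F_+ .
\]
Then
\[
P_<\Uap=\tau_0P_<U[u]+\sum_\pm[\cM,\tau_\pm]\big(\cH F_\pm-U[u]\big),
\]
and each commutator is a matrix function of size $O(1/k)$.

In \eqref{herg}, the amplitude is $\bj\hat F+O(|p|/k)|\hat F|$, and
\[
k\sqrt{k^2-|p|^2}=k^2-\omega(p)+O(|p|^6/k^4).
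\]
So, uniformly for $2\le\pm z\le3$, the $L^2_x$ norm of $\cH F_\pm-U[u]$ is $\prec N/k+N^6/k^4\le2\cE$. Each of these two fields, multiplied by $|x|/k$, has $L^2_x$ norm $\prec N/k$. Using Propositions \ref{p:env} and \ref{p:max}, and $dZ=k\,dz$, we find that $P_<\Uap=f_0+f_1$ with
\[
\|\varpi^{-1}f_0\|_{L^2(\R^3)}\prec k^{-1/2}\cE,\qquad f_1=-\frac12\sum_{j=1}^2(\partial_jb_<)\,e^{ikZ}\bj h_j .
\]

We next check that
\[
\tilde U=\Uap-\Uin=\tau_0(U[u]-\cH F)+\tau_+\cH(F_+-F)
\]
is outgoing. Define $\tilde U_\mu$ by replacing $k$ with $k+i\mu$ in the formula \eqref{herg} for the last term, everywhere except in $\varphi(p/k)$. That term then decays exponentially as $Z\to\infty$, so $\tilde U_\mu$ lies in the domain of $\cM$. Moreover $(P_<-i\mu)\tilde U_\mu$ is supported in $|z|\le3$, and $\varpi^{-1}(P_<-i\mu)\tilde U_\mu\to\varpi^{-1}P_<\tilde U$ in $L^2$ as $\mu\downarrow0$. Hence $\tilde U=R_<P_<\tilde U$. Since $P_<\Uin=-b_<\Pi\Uin$, this means that
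\[
\Uap-U_<=R_<(f_0+f_1).
\]

By Proposition \ref{p:stab}, $\|\varpi R_<f_0\|\prec k^{1/2}\cE$. The term $f_1$ occurs only when $y\ell(1+N^2/k)\le\cE$. Its $L^2$ norm may be too large, so we use \eqref{form} instead.

As matrices, $|\cM(\zeta)-k|\le||\zeta|-k|+|\zeta|-\cM(\zeta)$. Also $\langle\bj h,\cM(\zeta)\bj h\rangle=\xi|\bj h|^2$ for $h\in\C^2$. Hence
\[
\langle\bj h,|\cM(\zeta)-k|\,\bj h\rangle\le\big(3|\xi-k|+|p|^2/k\big)|\bj h|^2 .
\]
Writing $|\cdot|_*=\sup_z\|\cdot\|_{L^2_x}$, we deduce from this and \eqref{h} that
\[
\|A_0^{-1/2}e^{ikZ}\bj h_j\|^2\le C\big(ky|h_j|_*^2+|h_j|_*|\partial_zh_j|_*+|\nabla h_j|_*^2\big)\prec\frac{(y\ell)^2}k\Big(1+\frac{N^2}k\Big).
\]
Now \eqref{st} and \eqref{form} give
\begin{align*}
\|\varpi R_<f_1\|&\le\sum_j\|T_<A_0^{-1/2}\|\;\|A_0^{1/2}\varpi^{-1}(\partial_jb_<)A_0^{1/2}\|\;\|A_0^{-1/2}e^{ikZ}\bj h_j\|\\
&\prec\delta N\,y\ell\,(1+N^2/k)^{1/2}\le k^{1/2}\cE .
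\end{align*}

With the second bound in \eqref{st}, we have shown that $\|\varpi(U-\Uap)\|\prec k^{1/2}\cE$. On $\cD$ we have $\varpi\ge c$ and $\Uap=U[u]$. Passing from $dZ$ to $dz$ removes the factor $k^{1/2}$. The first assertions of \eqref{env} and of Proposition \ref{p:max} finish the proof.
\end{proof}

\subsection{The size of the error}

Let $\epsilon=(\alpha-1)\gamma/8$. Let $\Omega$ be the event on which the conclusions of Theorem \ref{t1}(i) hold and the norm in Proposition \ref{p:comp} is at most $k^\epsilon\cE$. It has overwhelming probability.

The spectral density of $V_>$ is at most $C(N+|p|)^{-2-\alpha}$. Plancherel's theorem in $\xi$ therefore gives $\IE(\vartheta-\vartheta_<)^2\le C\delta^2$. Together with Lemma \ref{l:ito}(a), this yields
\[
\err(\Psi^\sharp)\le k^\epsilon\cE+C\delta\le Ck^\epsilon\cE .
\]
By \eqref{E1} and \eqref{E2}, these are the bounds on $\err(\Psi^\sharp)$ in both theorems.

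It remains to compare $\Psi^\sharp$ with $\Psi$, using \eqref{exact}. We separate the jumps of size at least $\sqrt k$ and apply Doob's inequality to the others. For $|z|\le2$ this gives
\[
\IE\|\Psi^\sharp(z)-\Psi(z)\|^2\le C\,\IE\min\Big(1,\sup_s\frac{|p_s|^2}k\Big)\le\frac Ck+C\int\min\Big(1,\frac{|p|^2}k\Big)\nu(dp)\le C\ff^2 .
\]
The left side is also at most $4$. This proves Theorem \ref{t1} and the upper bounds in Theorem \ref{t2}.

For the lower bound, note that $p_s=p_1$ for $s\ge1$. The phase in \eqref{exact} is thus an affine function of $z\in[1,2]$, with slope $|p_1|^4/(8k^2)$. When this slope is at least $1/8$, the mean of the cosine over $[1,2]$ is at most $1-c$. Hence
\[
\int_1^2\IE\|\Psi^\sharp-\Psi\|^2dz\ge c\,\IP(|p_1|\ge\sqrt k).
\]
Reversing the sign of the first jump of size at least $\sqrt k$ preserves the law of the process. If there is such a jump, at least one of the two resulting values of $|p_1|$ is $\ge\sqrt k$. By \eqref{rough},
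\[
\IP(|p_1|\ge\sqrt k)\ge\frac12\Big(1-\exp\Big[-\nu(|p|\ge\sqrt k)\int\chi_0^2\,dz\Big]\Big)\ge c\min(\ff^2,1).
\]
By Lemma \ref{l:ito}(a) and (b), the parts of $\Psi$ and $\Psi^\sharp$ in $|x|>k$ have root mean square norm at most $C(\delta+N/k)\le C\cE$. The contribution of $\Omega^c$ is at most $C\IP(\Omega^c)^{1/2}\le C\cE$. Therefore
\[
\err(\Psi)\ge c\min(\ff,1)-C\cE-\err(\Psi^\sharp)\ge\frac c2\min(\ff,1).
\]
This completes the proof of Theorem \ref{t2}. \qed

\begin{proof}[Proof of Corollary \ref{c1}]
For fixed $\sigma$ we have $\ff\to0$ and $\fm\le\sigma^{1+2/\alpha}k^{H-1/2}$. So Theorem \ref{t1} applies with any $\gamma<\min(1/4,1/2-H)$, and $\err(\Psi)\to0$. Now compare the solutions of \eqref{ito} with amplitudes $a_k(\cdot,0)$ and $a_\infty$, built from the same noise. The law of the second does not depend on $k$. With a fixed cutoff $N\ge\sigma^{2/\alpha}$, their difference tends to zero in mean square, by \eqref{stab}, Lemma \ref{l:ito}(b) and dominated convergence. Lemma \ref{l:ito}(a) removes the cutoff uniformly in $k$.
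\end{proof}

\end{document}
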